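\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\def\d{\mathrm{d}}
\def\D{\mathscr D}
\def\dom{\mathcal D}
\def\e{\mathrm{e}}
\def\H{\mathcal H}
\def\M{\mathsf M}
\def\R{\mathbb R}
\def\S{\mathbb S}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\ltwo{\mathsf{L}^2}
\def\eps{\varepsilon}
\DeclareMathOperator*{\slim}{s-lim}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{Commutator criteria for absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $U$ be a unitary operator whose averaged commutators $D_N=\frac1N[A,U^N]U^{-N}$ converge strongly to an operator $D$. It is known that $U$ is then strongly mixing in $\ker(D)^\perp$. We show that the same hypothesis gives a uniform version of mixing and spectral measures of packing dimension one, and that the spectrum in $\ker(D)^\perp$ is purely absolutely continuous if $\sum_NN^{-1}\|(D_N-D)\varphi\|^2<\infty$ for a dense set of vectors in the domain of $A$. This logarithmic condition is optimal. Our method also yields countable Lebesgue spectrum for $C^1$ cocycles of nonzero degree over arbitrary ergodic translations of tori, and absolutely continuous spectrum for $C^1$ time changes of horocycle flows.
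\end{abstract}

\section{Introduction}

In \cite{Tie14}, R. Tiedra de Aldecoa gave a commutator criterion for the strong mixing of a discrete flow $\{U^N\}_{N\in\Z}$ or a continuous flow $\{\e^{-itH}\}_{t\in\R}$ in a Hilbert space $\H$. In the discrete case it reads as follows. Let $A$ be self-adjoint with $U\in C^1(A)$, and suppose that the degree
$$
D:=\slim_{N\to\infty}D_N,\qquad D_N:=\frac1N\big[A,U^N\big]U^{-N},
$$
exists. Then $U$ is strongly mixing, and so has purely continuous spectrum, in $\ker(D)^\perp$. An invariance assumption on $\dom(A)$ made in \cite{Tie14} was later removed by S. Richard and Tiedra de Aldecoa \cite{RT15}.

Two ways of passing from mixing to absolute continuity are available in this setting. The first uses square-summable correlations. It requires
\begin{equation}\label{eq_old}
\sum_{N\ge1}\|(D_N-D)\varphi\|^2<\infty\quad\hbox{for all }\varphi\in\dom(A),
\end{equation}
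together with an invariance assumption (\cite[Rem.~3.2(a)]{Tie14}, \cite[Sec.~2.3]{RT21}). The second uses Mourre theory. It requires convergence of $D_N$ in norm, a Dini condition on $[A,U]$ and a lower bound on $D^2$ \cite[Thm.~2.8]{Tie16}.

We improve the criterion in two respects (Theorem \ref{thm_unitary}). First, the existence of $D$ alone implies more than mixing. In the limit $\langle\varphi,U^N\psi\rangle\to0$ one can replace $U^N$ by any combination $p(U)$ of $U^N,\ldots,U^{2N}$ with $|p|\le1$ on the unit circle, uniformly in $p$. Moreover, the spectral measures in $\ker(D)^\perp$ vanish on all sets of packing dimension less than one. Second, the spectrum in $\ker(D)^\perp$ is purely absolutely continuous as soon as
\begin{equation}\label{eq_new}
\sum_{N\ge1}\frac1N\,\|(D_N-D)\varphi\|^2<\infty
\end{equation}
for $\varphi$ in a dense subspace of $\H$ contained in $\dom(A)$. The rate $(\log N)^{-1/2-\eps}$ is therefore enough, whereas \eqref{eq_old} asks for more than $N^{-1/2}$. We use no invariance assumption, no second commutator and no lower bound on $D^2$, and $[A,U]$ may be unbounded. Condition \eqref{eq_new} is optimal: for each sufficiently regular rate violating it, such as $(\log N)^{-1/2}$, there is an example with $U\in C^\infty(A)$, $D=-1$ and purely singular spectrum (Example \ref{ex_riesz}). Continuous flows are treated in Theorem \ref{thm_self}.

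As applications, we return to two classes of $C^1$ systems shown to be mixing in \cite{Tie14}. For skew products of tori with nonzero degree, countable Lebesgue spectrum was known under additional conditions on the derivative of the cocycle, such as bounded variation (A. Iwanik, M. Lema\'nczyk and D. Rudolph \cite{ILR93}) or Dini continuity \cite{Tie12b,Tie16}. We prove it for every $C^1$ cocycle over every ergodic translation (Example \ref{ex_skew}). For time changes of horocycle flows on compact surfaces, absolute continuity is due to G. Forni and C. Ulcigrai \cite{FU12} in the smooth case, and to Tiedra de Aldecoa \cite{Tie12b,Tie15} down to a regularity slightly below $C^2$. On surfaces of finite area it was obtained under Kushnirenko's smallness condition \cite{Tie12a,Sim16}. We prove it for all $C^1$ time changes on compact surfaces, and on surfaces of finite area for those with bounded first derivatives and speed bounded above and below (Example \ref{ex_horocycle}).

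The proofs do not estimate correlations one at a time. We use the symmetry of $A$ on a whole block of the orbit of $\varphi$ to bound a Fisher information of the Poisson integral of the spectral measure. Bounding a Fisher information by the variance of a generator is a familiar idea in quantum estimation theory \cite{BC94}. The passage from a square-summability condition over scales to absolute continuity is in the spirit of Kakutani's theorem \cite{Kak48} and of the work of R. Fefferman, C. Kenig and J. Pipher on weights \cite{FKP91}.

Section \ref{sec_poisson} contains the estimates on Poisson integrals. Discrete flows, Riesz products and skew products are the subject of Section \ref{sec_unitary}, and continuous flows and horocycle flows that of Section \ref{sec_self}.

We leave two questions open. Does Example \ref{ex_skew} extend to all absolutely continuous cocycles on the circle? And is the maximal spectral type in Example \ref{ex_horocycle} equivalent to Lebesgue measure, as it is for smooth time changes on compact surfaces \cite{FU12}?

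\section{Commutators and Poisson integrals}\label{sec_poisson}

Scalar products are antilinear in the first argument. For $A$ self-adjoint and $S$ bounded, $S\in C^k(A)$ means that $t\mapsto\e^{-itA}S\e^{itA}$ is strongly $C^k$. If $S\in C^1(A)$, then $S\dom(A)\subset\dom(A)$ and $AS-SA$ extends to a bounded operator $[A,S]$. If $U\in C^1(A)$ is unitary, then all its powers belong to $C^1(A)$ (see \cite[Chap.~5--6]{ABG96}). We write $E^U$ for the spectral measure of $U$ on the unit circle $\S^1$, and we set $\mu_{\varphi,\psi}:=\langle\varphi,E^U(\cdot)\psi\rangle$ and $\mu_\varphi:=\mu_{\varphi,\varphi}$.

Let $\ell$ be the normalised Lebesgue measure on $\S^1$. For a complex measure $\sigma$ on $\S^1$ and a function $\Psi$ on the open unit disc, set
$$
P\sigma(z):=\int\d\sigma(\zeta)\,\frac{1-|z|^2}{|1-\bar z\zeta|^2},\qquad
\M_r(\Psi):=\int\d\ell(\zeta)\,\Psi(r\zeta).
$$
Differentiating the kernel gives
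\begin{equation}\label{eq_harnack}
|\nabla P\sigma(z)|\le2(1-|z|^2)^{-1}P|\sigma|(z),
\end{equation}
and Green's formula for $\Psi$ of class $C^2$ reads
\begin{equation}\label{eq_green}
\M_R(\Psi)=\Psi(0)+\int_0^R\d r\,r\log(R/r)\,\M_r(\Delta\Psi),\quad 0<R<1.
\end{equation}
The weight in \eqref{eq_green} is at most $1-r$.

Let $\mathcal M_0$ be the space of measures $\sigma$ with $\lim_{r\nearrow1}(1-r)\M_r(|\nabla P\sigma|)=0$. By \eqref{eq_harnack}, it is closed for the total variation norm. It is also stable under complex conjugation and under the reflection $\zeta\mapsto\bar\zeta$. Finally, let $\mathcal P_N$ be the set of polynomials $p(\zeta)=\sum_{k=N}^{2N}p_k\zeta^k$ with $|p|\le1$ on $\S^1$.

\begin{Lemma}\label{lem_M0}
Let $\sigma\in\mathcal M_0$.
\begin{enumerate}
\item[(a)] One has $\lim_{N\to\infty}\sup_{p\in\mathcal P_N}\big|\int\d\sigma\,p\big|=0$.
\item[(b)] If $\sigma$ is a probability measure, its support has upper box dimension $1$.
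\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Take $w\in\mathsf L^1(\R)$ with $\int\d t\,w(t)\e^{ist}=\e^s/s$ for $s\in[1,2]$, and set $r:=\e^{-1/N}$. For $p\in\mathcal P_N$, the polynomial
$$
\widetilde p(\zeta):=\sum_kp_kk^{-1}r^{-k}\zeta^k=\frac1N\int\d t\,w(t)\,p(\e^{it/N}\zeta)
$$
is bounded on $\S^1$ by $\|w\|_1/N\le2\|w\|_1(1-r)$. With $c_k:=\int\d\sigma\,\zeta^k$, one has $\bar z\partial_{\bar z}P\sigma=\sum_{k\ge1}kc_k\bar z^k$. Hence
$$
\Big|\int\d\sigma\,p\Big|=\Big|\int\d\ell(\zeta)\,(\bar z\partial_{\bar z}P\sigma)(r\zeta)\,\widetilde p(\zeta)\Big|
\le2\|w\|_1(1-r)\M_r(|\nabla P\sigma|),
$$
which tends to $0$.

(b) Set $h:=P\sigma$. Since $\Delta(h\log h)=|\nabla h|^2/h$ and $h(0)=1$, formulas \eqref{eq_harnack} and \eqref{eq_green} give
\begin{equation}\label{eq_entropy}
\M_R(h\log h)\le2\int_0^R\d r\,\M_r(|\nabla h|)=o\Big(\log\frac1{1-R}\Big),\quad R\nearrow1.
\end{equation}
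Let $K_R$ be the set of points at arc distance at most $1-R$ from the support. If the dimension is less than $1$, then $\ell(K_R)\le C(1-R)^\gamma$ for some $C,\gamma>0$. At arc distance at most $1-R$, the Poisson kernel of radius $R$ is at least $\frac1{4(1-R)}$. Thus $\int_{K_R}\d\ell(\zeta)\,h(R\zeta)\ge\frac1{4\pi}$. Now integrate the inequality $ab\le a\log a+\e^b$ with $a=h(R\zeta)$ and $b=\gamma\log\big(\frac1{1-R}\big)\chi_{K_R}(\zeta)$. This gives
$$
\frac\gamma{4\pi}\log\frac1{1-R}\le\M_R(h\log h)+1+C,
$$
contrary to \eqref{eq_entropy}.
\end{proof}

\begin{Lemma}\label{lem_ac}
Let $\mu\ne0$ be a finite positive measure and $\nu$ a real measure on $\S^1$, with $|\nu|\le\mu$. If
$$
\int_0^1\d r\,(1-r)\,\M_r\big(|\nabla P\nu|^2/P\mu\big)<\infty,
$$
then $\nu$ is absolutely continuous with respect to $\ell$.
\end{Lemma}

\begin{proof}
Set $f:=P\nu$, $h:=P\mu$ and $\Psi_L:=f^2/(h+L)$ for $L\ge0$. Since $f$ and $h$ are harmonic,
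$$
\Delta\Psi_L=\frac2{h+L}\Big|\nabla f-\frac f{h+L}\nabla h\Big|^2\ge0.
$$
The vector on the right is a convex combination of $\nabla f$ and $\nabla f-\frac fh\nabla h$. Therefore
$$
\Delta\Psi_L\le\frac h{h+L}\Big(\frac{2|\nabla f|^2}h+\Delta\Psi_0\Big).
$$
Both terms in the parentheses are integrable for the measure $r\log(1/r)\,\d r\,\d\ell$. For the first, this is the hypothesis. For the second, it follows from \eqref{eq_green}, because $\Psi_0\le h$ and $\M_R(h)=\mu(\S^1)$. So \eqref{eq_green} and dominated convergence show that $\eta_L:=\sup_{R<1}\M_R(\Psi_L)$ tends to $0$ as $L\to\infty$.

For $g\in C(\S^1)$, apply the Cauchy--Schwarz inequality to $\int\d\ell(\zeta)\,g(\zeta)f(R\zeta)$ and let $R\nearrow1$. One gets
$$
\Big|\int\d\nu\,g\Big|^2\le\eta_L\int\d(\mu+L\ell)\,|g|^2.
$$
This extends to bounded Borel functions by density in $\ltwo(\mu+\ell)$. If $\ell(\Theta)=0$, it gives $|\nu(\Theta)|^2\le\eta_L\,\mu(\Theta)$ for all $L$, and so $\nu(\Theta)=0$.
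\end{proof}

The next proposition is the central estimate of the paper. The auxiliary operator in it may change with the time scale $N\in\mathcal N:=\{1,2,4,8,\ldots\}$.

\begin{Proposition}\label{prop_key}
Let $U$ be unitary, and let $\varphi,\xi\in\H$ be such that the measure $\nu:=\mu_{\varphi,\xi}$ is real. For each $N\in\mathcal N$, let $A_N$ be a symmetric operator whose domain contains $\varphi,U\varphi,\ldots,U^{N-1}\varphi$, and define $\eps_N\ge0$ by
$$
\eps_N^2:=\frac1{N^3}\sum_{n=0}^{N-1}\big\|A_NU^n\varphi-nU^n\xi\big\|^2.
$$
\begin{enumerate}
\item[(a)] If $\eps_N\to0$, then $\nu\in\mathcal M_0$.
\item[(b)] If $\sum_{N\in\mathcal N}\eps_N^2<\infty$, then $\nu$ is absolutely continuous.
\end{enumerate}
\end{Proposition}

\begin{proof}
Set $\mu:=\mu_\varphi+\mu_\xi+\ell$, $h:=P\mu$ and $c_k:=\langle\varphi,U^k\xi\rangle$. Then $|\nu|\le\mu$ and $h\ge1$. Since $\nu$ is real, one has $c_{-k}=\overline{c_k}$ and
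$$
|\nabla P\nu(z)|=2\Big|\sum_{k\ge1}kc_k\bar z^{k-1}\Big|.
$$

Fix $N\in\mathcal N$. For $0\le n<4N$, write $x_n:=U^n\varphi$ and $e_n:=A_{4N}x_n-nU^n\xi$. The equality $\langle x_m,A_{4N}x_n\rangle=\langle A_{4N}x_m,x_n\rangle$ becomes
\begin{equation}\label{eq_toeplitz}
(n-m)c_{n-m}=\langle e_m,x_n\rangle-\langle x_m,e_n\rangle.
\end{equation}
Let $K\in\{2N,3N\}$. Multiply \eqref{eq_toeplitz} by $\bar z^{n-m-1}$, and sum over $m=N-1-i$ and $n=K+j$ with $0\le i,j<N$. The difference $n-m$ takes the value $k$ exactly $(N-|k-K|)_+$ times, so
\begin{align*}
S_{N,K}(z)&:=\sum_k(N-|k-K|)_+\,kc_k\bar z^{k-1}\\
&=\bar z^{K-N}\Big\langle\sum_iz^ie_{N-1-i},\sum_j\bar z^jx_{K+j}\Big\rangle
-\bar z^{K-N}\Big\langle\sum_iz^ix_{N-1-i},\sum_j\bar z^je_{K+j}\Big\rangle.
\end{align*}
Let $r:=|z|$. For $\zeta\in\S^1$, one has $|\sum_{j<N}(\bar z\zeta)^j|\le2/|1-\bar z\zeta|$. By the spectral theorem, each of the two sums containing the vectors $x_n$ therefore has squared norm at most
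$$
\int\d\mu_\varphi(\zeta)\,\frac4{|1-\bar z\zeta|^2}\le\frac{4h(z)}{1-r}.
$$
By Parseval's identity, the squared norm of each of the other two sums has mean at most $(4N)^3\eps_{4N}^2$ on the circle of radius $r$. Consequently,
\begin{equation}\label{eq_block}
\M_r\big(|S_{N,K}|^2/h\big)^{1/2}\le32\,r^N(1-r)^{-1/2}N^{3/2}\eps_{4N}.
\end{equation}

The function $\lambda_N(k):=\frac1N(N-|k-2N|)_++\frac1{2N}(N-|k-3N|)_+$ rises linearly from $0$ to $1$ on $[N,2N]$, falls linearly to $0$ on $[2N,4N]$, and vanishes elsewhere. Hence $\sum_{N\in\mathcal N}\lambda_N(k)=1$ for $k\ge2$, and
$$
\sum_{k\ge1}kc_k\bar z^{k-1}=c_1+\sum_{N\in\mathcal N}\frac1N\Big(S_{N,2N}(z)+\frac12S_{N,3N}(z)\Big).
$$
Put $y:=1-r$ and $\kappa(s):=s^{1/2}\e^{-s}$. Using \eqref{eq_block} and $r^N\le\e^{-Ny}$, we obtain
\begin{equation}\label{eq_fisher}
J(y):=y\,\M_r\big(|\nabla P\nu|^2/h\big)^{1/2}\le2|c_1|y+96\sum_{N\in\mathcal N}\kappa(Ny)\,\eps_{4N}.
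\end{equation}
Note that $\sup_{y>0}\sum_{N\in\mathcal N}\kappa(Ny)<\infty$ and $\int_0^\infty\frac{\d y}y\,\kappa(Ny)=\sqrt\pi$.

If $\eps_N\to0$, then \eqref{eq_fisher} gives $J(y)\to0$ as $y\searrow0$. Since $y\,\M_r(|\nabla P\nu|)\le\mu(\S^1)^{1/2}J(y)$, this proves (a). If $\sum_N\eps_N^2<\infty$, then \eqref{eq_fisher} and the Cauchy--Schwarz inequality give $\int_0^1\frac{\d y}y\,J(y)^2<\infty$. This is the hypothesis of Lemma \ref{lem_ac}, and (b) follows.
\end{proof}

\section{Absolute continuity for discrete flows}\label{sec_unitary}

We now state the main theorem. Two examples follow its proof, the first on optimality and the second on skew products. We write $\dim_{\rm P}$ for the packing dimension: $\dim_{\rm P}(\Theta)<1$ implies that $\Theta$ is covered by countably many compact sets of upper box dimension less than $1$ \cite[Chap.~3]{Fal03}.

\begin{Theorem}[Discrete flows]\label{thm_unitary}
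Let $U$ be a unitary operator and $A$ a symmetric operator in $\H$. Let $\D$ be a dense subspace of $\H$ with $U^{-N}\D\subset\dom(A)$ for all $N\ge0$. Suppose that the norm limit
$$
D\varphi:=\lim_{N\to\infty}D_N\varphi,\qquad D_N\varphi:=\frac1N\big(A-U^NAU^{-N}\big)\varphi,
$$
exists for every $\varphi\in\D$, and let $\H_D$ be the smallest closed subspace containing $D\D$ and reducing $U$. Then,
\begin{enumerate}
\item[(a)] $\lim_{N\to\infty}\sup_{p\in\mathcal P_N}|\langle\varphi,p(U)\psi\rangle|=0$ for all $\varphi\in\H_D$ and $\psi\in\H$,
\item[(b)] $E^U(\Theta)\H_D=\{0\}$ for every Borel set $\Theta\subset\S^1$ with $\dim_{\rm P}(\Theta)<1$,
\item[(c)] if \eqref{eq_new} holds for every $\varphi\in\D$, then $U|_{\H_D}$ has purely absolutely continuous spectrum.
\end{enumerate}
\end{Theorem}

Suppose that $A$ is self-adjoint, that $U\in C^1(A)$ and that the strong limit $D$ exists. Then $\D$ can be any dense subspace of $\H$ contained in $\dom(A)$. As $D$ is bounded, self-adjoint and commutes with $U$, one has $\H_D=\ker(D)^\perp$. The conclusions of \cite[Thm.~3.1]{Tie14} are thus the case $p(\zeta)=\zeta^N$ of (a) and the case where $\Theta$ is a point in (b).

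\begin{proof}[Proof of Theorem \ref{thm_unitary}]
Take $\varphi\in\D$. For $n\ge1$, one has
\begin{equation}\label{eq_error}
-AU^{-n}\varphi-nU^{-n}D\varphi=U^{-n}\big(n(D_n-D)\varphi-A\varphi\big),
\end{equation}
and the norm of this vector is $o(n)$. Fix $k\in\Z$, divide the equality
$$
\langle U^{-m}\varphi,AU^{-m-k}\varphi\rangle=\langle AU^{-m}\varphi,U^{-m-k}\varphi\rangle
$$
by $m$, and let $m\to\infty$. This gives $\langle\varphi,U^{-k}D\varphi\rangle=\langle D\varphi,U^{-k}\varphi\rangle$. Hence the measure $\mu_{\varphi,D\varphi}$ is real.

We apply Proposition \ref{prop_key} to $U^{-1}$, with $A_N=-A$ and $\xi=D\varphi$. Passing to $U^{-1}$ only reflects the spectral measures. By \eqref{eq_error},
\begin{equation}\label{eq_eps}
\eps_N^2\le\frac2{N^2}\|A\varphi\|^2+\frac2{N^3}\sum_{n=1}^{N-1}n^2\|(D_n-D)\varphi\|^2.
\end{equation}
So $\eps_N\to0$ and $\mu_{\varphi,D\varphi}\in\mathcal M_0$. By polarisation, $\mu_{\psi,D\varphi}\in\mathcal M_0$ for all $\psi,\varphi\in\D$. Since $\mathcal M_0$ is closed and $\D$ is dense, $D\D$ is contained in the closed subspace
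$$
\H_0:=\{\varphi\in\H\mid\mu_{\psi,\varphi}\in\mathcal M_0\hbox{ for all }\psi\in\H\}.
$$
This subspace is invariant under each bounded Borel function $g(U)$, because $\mu_{\psi,g(U)\varphi}=\mu_{g(U)^*\psi,\varphi}$. Therefore $\H_D\subset\H_0$.

(a) Apply Lemma \ref{lem_M0}(a) to $\mu_{\varphi,\psi}=\overline{\mu_{\psi,\varphi}}$.

(b) It is enough to treat a compact set $\Theta$ of upper box dimension less than $1$. If $E^U(\Theta)\H_D$ contained a unit vector $\varphi$, then $\mu_\varphi$ would be a probability measure in $\mathcal M_0$ supported in $\Theta$. Lemma \ref{lem_M0}(b) excludes this.

(c) One has $\sum_{N\in\mathcal N,\,N>n}N^{-3}\le2n^{-3}$. So \eqref{eq_new} and \eqref{eq_eps} give $\sum_{N\in\mathcal N}\eps_N^2<\infty$, and $\mu_{\varphi,D\varphi}$ is absolutely continuous for each $\varphi\in\D$. Let $\ell(\Theta)=0$. By polarisation, $\langle\psi,E^U(\Theta)D\varphi\rangle=0$ for all $\psi,\varphi\in\D$, and thus $E^U(\Theta)D\D=\{0\}$. Hence $D\D$ lies in the absolutely continuous subspace of $U$, which is closed and reduces $U$.
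\end{proof}

\begin{Remark}
Point (b) does not follow from mixing. By Salem's theorem \cite[Chap.~IV]{Sal63}, the Fourier coefficients of the Cantor measure $\sigma$ with dissection ratio $2/5$ tend to zero, since $5/2$ is not a Pisot number. Multiplication by $\zeta$ in $\ltwo(\sigma)$ is therefore strongly mixing. But the support of $\sigma$ has packing dimension $\log2/\log(5/2)<1$. So no choice of $A$ gives this operator a nonzero degree.
\end{Remark}

In the examples, $C$ denotes constants which may change from line to line.

\begin{Example}[Riesz products and optimality]\label{ex_riesz}
Let $(\delta_N)_{N\ge1}$ be a positive sequence decreasing to $0$, with $N^{1/4}\delta_N$ nondecreasing and $\sum_N\delta_N^2/N=\infty$. For instance, one can take $\delta_N=(2+\log N)^{-1/2}$.

\smallskip\noindent{\bf Claim.} \emph{There exist a self-adjoint operator $A$, a unitary operator $U\in C^\infty(A)$ and a dense subspace $\D\subset\dom(A)$ such that $D=-1$, $\|(D_N-D)\varphi\|=O(\delta_N)$ for every $\varphi\in\D$, and $U$ has purely singular continuous spectrum.}\smallskip

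Set $a_l:=\delta_{4^l}/(2\delta_1)\le\frac12$ and $R_k(\e^{i\theta}):=\prod_{l=1}^k\big(1+a_l\cos(4^l\theta)\big)$, with $R_0:=1$. Since $\sum_la_l^2=\infty$, the weak limit $\mu$ of the probability measures $R_k\ell$ is singular by Zygmund's theorem on Riesz products \cite[Chap.~V, \S7]{Zyg59}. Let $U$ be the multiplication by $\zeta$ in $\H:=\ltwo(\mu)$, and let $\D$ be the space of trigonometric polynomials. Let $\Pi_m$ be the orthogonal projection onto $V_m:=\mathrm{span}\{\zeta^j\mid|j|\le m\}$, with $\Pi_m:=0$ for $m<0$, and set
$$
A:=\sum_{m\ge0}m\,(\Pi_m-\Pi_{m-1}).
$$
Since $U^{\pm1}V_m\subset V_{m+1}$, the operator $U$ is block tridiagonal with respect to the eigenspaces of $A$. So $\e^{-itA}U\e^{itA}$ is a trigonometric polynomial in $t$, and $U\in C^\infty(A)$.

Let $4^{k-1}<N\le4^k$ with $k\ge1$. The polynomial $R_k$ has degree less than $4^{k+1}/3$, and $\mu$ and $R_k\ell$ have the same Fourier coefficients up to order $2\cdot4^k$. Thus they define the same scalar product on $V_N$. Let $1\le l\le k$ and $p\in V_{N-4^l}$. All frequencies of $\bar p\,\zeta^{-N}$ are at most $-4^l$, so $\int\d\ell\,\bar p\,\zeta^{-N}R_{l-1}=0$. It follows that
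$$
|\langle p,\zeta^{-N}\rangle|=\Big|\int\d\ell\,\bar p\,\zeta^{-N}(R_k-R_{l-1})\Big|\le\|1-R_{l-1}/R_k\|_\infty\,\|p\|.
$$
Our assumptions give $a_l\le2^{(k-l)/2}a_k$. Hence, with $j:=k-l$,
$$
\|\Pi_{N-4^l}\,\zeta^{-N}\|\le\prod_{i=l}^k(1-a_i)^{-1}-1\le2^{j+1}(j+1)\,a_l\le2(j+1)2^{3j/2}a_k.
$$
On $V_N$, the commuting operators $A$ and $\Pi_m$ satisfy $0\le N-A\le4+\sum_{l=1}^k4^{l+1}\Pi_{N-4^l}$. Therefore
$$
\|(N-A)\zeta^{-N}\|\le4+8\cdot4^ka_k\sum_{j\ge0}(j+1)2^{-j/2}\le CN\delta_N.
$$
Using this bound with $N-m$ in place of $N$, we get $\|(D_N+1)\zeta^m\|=O(\delta_N)$ for each $m\in\Z$. The operators $D_N$ are uniformly bounded, so $D=-1$. The spectrum of $U$ is singular by construction, and it is continuous by Theorem \ref{thm_unitary}(b).
\end{Example}

\begin{Example}[Skew products of tori]\label{ex_skew}
Let $\T^d:=\R^d/\Z^d$, and let $\alpha\in\R^d$ with $1,\alpha_1,\ldots,\alpha_d$ rationally independent. Each $\phi\in C^1(\T^d;\T^{d'})$ has the form $\phi(x)=Bx+\eta(x)$, with $B$ an integer matrix and $\eta\in C^1(\T^d;\R^{d'})$. The Koopman operator of the skew product $(x,g)\mapsto(x+\alpha,g+\phi(x))$ is the direct sum over $q\in\Z^{d'}$ of the operators
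$$
(U_q\varphi)(x):=\e^{2\pi iq\cdot\phi(x)}\varphi(x+\alpha),\quad\varphi\in\ltwo(\T^d).
$$

\smallskip\noindent{\bf Claim.} \emph{If $B^{\sf T}q\ne0$, then the maximal spectral type of $U_q$ is Lebesgue. Hence, for $B\ne0$, the operator $\bigoplus_{B^{\sf T}q\ne0}U_q$ has countable Lebesgue spectrum.}\smallskip

We have no rate of convergence for $D_N$ here. Instead, we apply Proposition \ref{prop_key} with $\varphi=\xi=1$ and with operators $A_N$ adapted to each scale.

Set $b:=2\pi B^{\sf T}q$, $\omega:=2\pi q\cdot\eta$ and $\omega_n:=\sum_{l=0}^{n-1}\omega(\cdot+l\alpha)$. Then $U_q^n1=c_n\e^{i(nb\cdot x+\omega_n)}$ for some constants $c_n\in\S^1$. Let $\partial$ be the derivative in the direction $b/|b|$, let $Q$ be the self-adjoint operator $-i\partial$, and let $S_N:=\e^{-Q^2/N^2}$, which is a Gaussian average along that direction. Define
$$
v_N:=|b|+\frac1NS_N\partial\omega_N,\qquad\psi_n:=c_n\e^{i(nb\cdot x+S_N\omega_n)}\quad(0\le n<N).
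$$
By unique ergodicity, $\frac1N\partial\omega_N\to0$ uniformly. So $v_N\ge|b|/2$ for all large $N$, and for the remaining $N$ we put $A_N:=0$. For large $N$, multiplication by $v_N^{\pm1/2}$ preserves $\dom(Q)$, since $v_N$ and $\partial v_N$ are continuous. Thus $Q_N:=v_N^{-1/2}Qv_N^{-1/2}$ is self-adjoint on $\dom(Q)$, and
$$
(Q_N-n)\psi_n=\Big(v_N^{-1}S_N\big(\partial\omega_n-\tfrac nN\partial\omega_N\big)+\tfrac i2v_N^{-2}\partial v_N\Big)\psi_n.
$$
Let $A_N:=F(Q_N)$ with $F(s):=\min\{\max\{s,0\},N\}$. For $0\le n<N$, one has $|F(s)-n|\le\min\{N,|s-n|\}$, and so
$$
\|(A_N-n)U_q^n1\|\le N\|U_q^n1-\psi_n\|+\|(Q_N-n)\psi_n\|.
$$
Since $\|U_q^n1-\psi_n\|\le N\|(1-S_N)\omega\|$ and $\|\partial v_N\|\le\|\partial S_N\partial\omega\|$, it follows that
\begin{equation}\label{eq_three}
\eps_N\le N\|(1-S_N)\omega\|+\frac CN\|\partial S_N\partial\omega\|
+\frac CN\max_{n<N}\big\|\partial\omega_n-\tfrac nN\partial\omega_N\big\|.
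\end{equation}

Each term is a Fourier multiplier applied to $\partial\omega$. Consider a frequency $j\in\Z^d$ with $p_j:=2\pi|j\cdot b|/|b|\ne0$, and set $\beta_j:=\mathrm{dist}(j\cdot\alpha,\Z)>0$ and $m(s):=\min\{s,1/s\}$. The first two multipliers are bounded by $Cm(p_j/N)$. The sums $s_n:=\sum_{l=0}^{n-1}\e^{2\pi ilj\cdot\alpha}$ satisfy $|s_n-n|\le\pi n^2\beta_j$ and $|s_n|\le(2\beta_j)^{-1}$. So $\frac1N|s_n-\frac nNs_N|\le2\pi m(N\beta_j)$ for $n<N$, as in the square function estimate for ergodic averages of \cite{JOR96}. Thus \eqref{eq_three} gives
$$
\eps_N^2\le C\sum_{j:\,p_j\ne0}\big|\widehat{\partial\omega}(j)\big|^2\big(m(p_j/N)^2+m(N\beta_j)^2\big).
$$
As $\sum_{k\in\Z}m(2^ks)^2\le8/3$ for every $s>0$, we get $\sum_{N\in\mathcal N}\eps_N^2<\infty$. By Proposition \ref{prop_key}(b), the spectral measure $\mu_1$ of the function $1$ is absolutely continuous.

We finish with Helson's purity argument \cite{Hel86}. Multiplication by $\e^{2\pi ij\cdot x}$ conjugates $U_q$ to $\e^{2\pi ij\cdot\alpha}U_q$. So the spectral measure of $\e^{2\pi ij\cdot x}$ is the rotation of $\mu_1$ by $\e^{2\pi ij\cdot\alpha}$. The maximal spectral type of $U_q$ is therefore absolutely continuous and quasi-invariant under an irrational rotation. By ergodicity of that rotation, it is equivalent to $\ell$. Finally, if $B\ne0$, infinitely many $q$ satisfy $B^{\sf T}q\ne0$, which gives the countable multiplicity.
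\end{Example}

\section{Absolute continuity for continuous flows}\label{sec_self}

We pass to the flow generated by a self-adjoint operator $H$, with spectral measure $E^H$. If $A$ is self-adjoint and $(H-i)^{-1}\in C^1(A)$, then $W:=(H+i)^{-1}[iH,A](H-i)^{-1}$ is a bounded self-adjoint operator \cite[Thm.~6.2.10]{ABG96}.

\begin{Theorem}[Continuous flows]\label{thm_self}
Let $H$ and $A$ be self-adjoint operators with $(H-i)^{-1}\in C^1(A)$. Suppose that $D_t:=\frac1t\int_0^t\d s\,\e^{isH}W\e^{-isH}$ converges strongly to an operator $D$ as $t\to\infty$. Then,
\begin{enumerate}
\item[(a)] $E^H(\Lambda)\ker(D)^\perp=\{0\}$ for every Borel set $\Lambda\subset\R$ with $\dim_{\rm P}(\Lambda)<1$,
\item[(b)] if $\int_1^\infty\frac{\d t}t\,\|(D_t-D)\varphi\|^2<\infty$ for all $\varphi$ in a dense subspace of $\H$ contained in $\dom(A)$, then $H|_{\ker(D)^\perp}$ has purely absolutely continuous spectrum.
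\end{enumerate}
\end{Theorem}

The operator $D$ is bounded and self-adjoint, and it commutes with the flow. Thus $\ker(D)^\perp$ reduces $H$.

\begin{proof}
We use the following fact from the proof of \cite[Thm.~4.1]{Tie14}, which needs only $(H-i)^{-1}\in C^1(A)$. The operator $(H+i)^{-1}A(H-i)^{-1}$ is essentially self-adjoint on $\dom(A)$, and its closure $\widetilde A$ satisfies $\e^{-itH}\in C^1(\widetilde A)$ with $[\widetilde A,\e^{-itH}]=t\e^{-itH}D_t$.

For $U:=\e^{iH}$, this gives $\frac1N(\widetilde A-U^N\widetilde AU^{-N})=-D_N$ on $\dom(\widetilde A)$. So Theorem \ref{thm_unitary} applies to $U$ and $\widetilde A$, with $\H_D=\ker(D)^\perp$. Since $\|D_t-D_N\|\le2\|W\|/N$ for $t\in[N,N+1]$, the hypothesis of (b) implies \eqref{eq_new}. The map $\lambda\mapsto\e^{i\lambda}$ is locally bi-Lipschitz. It therefore preserves Borel sets, null sets and packing dimension. As $E^H(\Lambda)\le E^U(\e^{i\Lambda})$, both claims follow from Theorem \ref{thm_unitary}.
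\end{proof}

\begin{Example}[Time changes of horocycle flows]\label{ex_horocycle}
Let $\Gamma$ be a lattice in $\mathrm{PSL}(2,\R)$, and let $M:=\Gamma\backslash\mathrm{PSL}(2,\R)$ with its invariant probability measure $m$. The generators $X_1$ of the horocycle flow $h_t$, $X_2$ of the geodesic flow and $X_3$ of the opposite horocycle flow satisfy $[X_2,X_1]=X_1$, $[X_2,X_3]=-X_3$ and $[X_1,X_3]=2X_2$. For $u\in C^1(M)$, it follows that
\begin{equation}\label{eq_shear}
\begin{split}
X_2(u\circ h_t)&=(X_2u+tX_1u)\circ h_t,\\
X_3(u\circ h_t)&=(X_3u-2tX_2u-t^2X_1u)\circ h_t.
\end{split}
\end{equation}
Let $f\in C^1(M;(0,\infty))$, and assume that $f$, $g:=1/f$ and the $X_jf$ are bounded. This is automatic if $M$ is compact. The flow $\widetilde h_t$ of $fX_1$ preserves the measure $gm$. Its generator $H$ in $\H:=\ltwo(M,gm)$ is given by $\e^{itH}\varphi=\varphi\circ\widetilde h_t$. The invariant subspace $\D:=C^1_{\rm c}(M)$ is a core for $H$, and $H=-ifX_1$ on it.

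\smallskip\noindent{\bf Claim.} \emph{The operator $H$ has purely absolutely continuous spectrum in the orthocomplement of the constants.}\smallskip

The main step is to bound the ergodic integrals of $X_2g$, a function which is only continuous. We work first in $\ltwo(M,m)$, and use the following result of M. Ratner \cite{Rat87}. If $u$ has mean zero and its orbit under the rotation subgroup is H\"older continuous in $\ltwo(M,m)$, then $|\langle u,u\circ h_t\rangle|\le C(1+|t|)^{-2\gamma}$ for some $\gamma\in(0,\frac12)$. For the real function $u:=g-\int\d m\,g$, this gives
\begin{equation}\label{eq_ratner}
\Big\|\int_0^T\d t\,u\circ h_t\Big\|\le CT^{1-\gamma},\quad T\ge0.
\end{equation}
Since the $X_j$ are skew-symmetric and $[X_3,X_2]=X_3$, one has
$$
\langle X_2u,X_3v\rangle-\langle X_3u,X_2v\rangle=-\langle X_3u,v\rangle
$$
for smooth vectors $u,v$. By convolution on the group, this extends to bounded $C^1$ functions with bounded derivatives. We take $v=u\circ h_t$ and use \eqref{eq_shear}. With $G(t):=\langle X_2u,(X_2u)\circ h_t\rangle$ and $B_j(t):=\langle X_ju,u\circ h_t\rangle$, the result is $2tG(t)+t^2B_2'(t)+tB_3'(t)=O(1)$. The functions $G$, $B_j$ and $B_j'$ are bounded, so
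$$
2G(t)=-tB_2'(t)-B_3'(t)+O\big((1+t)^{-1}\big),\quad t\ge0.
$$
For $T\ge2$, an integration by parts then yields
$$
\Big\|\int_0^T\d t\,(X_2g)\circ h_t\Big\|^2=2\int_0^T\d t\,(T-t)G(t)=\int_0^T\d t\,(T-2t)B_2(t)+O(T\log T).
$$
By \eqref{eq_ratner}, $|\int_0^S\d t\,B_2(t)|\le CS^{1-\gamma}$. A second integration by parts shows that the last integral is $O(T^{2-\gamma})$. Hence
\begin{equation}\label{eq_rate}
\Big\|\int_0^T\d t\,(X_2g)\circ h_t\Big\|\le CT^{1-\gamma/2},\quad T\ge0,
\end{equation}
the case $T\le2$ being trivial.

We now compute the degree. One has $\widetilde h_t(x)=h_\tau(x)$, where $\tau=\tau(x,t)$ is the $C^1$ function defined by $\int_0^\tau\d s\,g(h_sx)=t$. Apply $X_2$ to this equation. By \eqref{eq_shear} and the identity $\int_0^\tau\d s\,s\,(X_1g)\circ h_s=\tau\,g\circ\widetilde h_t-t$, we get
$$
(\tau+X_2\tau)\,g\circ\widetilde h_t=t-I_t,\qquad I_t:=\int_0^\tau\d s\,(X_2g)\circ h_s.
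$$
Therefore, for $\varphi\in\D$,
\begin{equation}\label{eq_degree}
X_2(\varphi\circ\widetilde h_t)=(X_2\varphi)\circ\widetilde h_t+(t-I_t)\,(fX_1\varphi)\circ\widetilde h_t.
\end{equation}
For $t=N$, the value of $\tau$ lies in $[0,N\sup f]$. Divide this interval into $L$ equal parts, and replace $\tau$ by the nearest division point. This changes $I_N$ by at most $CN/L$. Summing \eqref{eq_rate} over the division points gives $\|I_N\|\le C(LN^{1-\gamma/2}+N/L)$. With $L:=\lceil N^{\gamma/4}\rceil$, we obtain $\|I_N\|\le CN^{1-\gamma/4}$, and the same holds for the equivalent norm of $\H$.

The operator $A:=-i\big(X_2+\frac12fX_2g\big)$ with domain $\D$ is symmetric in $\H$. Let $U:=\e^{-iH}$, so that $U^{-N}\varphi=\varphi\circ\widetilde h_N$. By \eqref{eq_degree},
$$
\|D_N\varphi+H\varphi\|\le\frac{C_\varphi}N\big(1+\|I_N\|\big)=O\big(N^{-\gamma/4}\big),\quad\varphi\in\D.
$$
Thus $D\varphi=-H\varphi$ and \eqref{eq_new} holds. Moreover $\H_D=\overline{H\D}=\ker(H)^\perp$. The kernel of $H$ consists of the constants, since $\widetilde h_t$ has the same invariant sets as the ergodic flow $h_t$. By Theorem \ref{thm_unitary}(c), $U$ has purely absolutely continuous spectrum in $\ker(H)^\perp$, and so does $H$, as in the proof of Theorem \ref{thm_self}.
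\end{Example}

\begin{thebibliography}{99}

\bibitem{ABG96} W. O. Amrein, A. Boutet de Monvel and V. Georgescu, \emph{$C_0$-groups, commutator methods and spectral theory of $N$-body Hamiltonians}, Birkh\"auser, 1996.

\bibitem{BC94} S. L. Braunstein and C. M. Caves, Statistical distance and the geometry of quantum states, \emph{Phys. Rev. Lett.} 72 (1994).

\bibitem{Fal03} K. Falconer, \emph{Fractal geometry}, 2nd ed., Wiley, 2003.

\bibitem{FKP91} R. Fefferman, C. Kenig and J. Pipher, The theory of weights and the Dirichlet problem for elliptic equations, \emph{Ann. of Math.} 134 (1991).

\bibitem{FU12} G. Forni and C. Ulcigrai, Time-changes of horocycle flows, arXiv:1202.4986.

\bibitem{Hel86} H. Helson, Cocycles on the circle, \emph{J. Operator Theory} 16 (1986).

\bibitem{ILR93} A. Iwanik, M. Lema\'nczyk and D. Rudolph, Absolutely continuous cocycles over irrational rotations, \emph{Israel J. Math.} 83 (1993).

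\bibitem{JOR96} R. L. Jones, I. V. Ostrovskii and J. M. Rosenblatt, Square functions in ergodic theory, \emph{Ergodic Theory Dynam. Systems} 16 (1996).

\bibitem{Kak48} S. Kakutani, On equivalence of infinite product measures, \emph{Ann. of Math.} 49 (1948).

\bibitem{Rat87} M. Ratner, The rate of mixing for geodesic and horocycle flows, \emph{Ergodic Theory Dynam. Systems} 7 (1987).

\bibitem{RT15} S. Richard and R. Tiedra de Aldecoa, Commutator criteria for strong mixing II. More general and simpler, arXiv:1510.00201.

\bibitem{RT21} S. Richard and R. Tiedra de Aldecoa, Decay estimates for unitary representations with applications to continuous- and discrete-time models, arXiv:2109.00108.

\bibitem{Sal63} R. Salem, \emph{Algebraic numbers and Fourier analysis}, Heath, 1963.

\bibitem{Sim16} L. D. Simonelli, Absolutely continuous spectrum for parabolic flows/maps, arXiv:1606.04962.

\bibitem{Tie12a} R. Tiedra de Aldecoa, Spectral analysis of time changes for horocycle flows, arXiv:1202.4640.

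\bibitem{Tie12b} R. Tiedra de Aldecoa, Commutator methods for the spectral analysis of uniquely ergodic dynamical systems, arXiv:1208.3784.

\bibitem{Tie14} R. Tiedra de Aldecoa, Commutator criteria for strong mixing, arXiv:1406.5777.

\bibitem{Tie15} R. Tiedra de Aldecoa, Spectral properties of horocycle flows for surfaces of constant negative curvature, arXiv:1506.06388.

\bibitem{Tie16} R. Tiedra de Aldecoa, Degree, mixing, and absolutely continuous spectrum of cocycles with values in compact Lie groups, arXiv:1605.04198.

\bibitem{Zyg59} A. Zygmund, \emph{Trigonometric series}, Vol.~I, 2nd ed., Cambridge University Press, 1959.

\end{thebibliography}

\end{document}
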